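\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathbf i}
\newcommand{\pp}{\mathcal P}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\fl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Expected suprema of Gaussian chaoses]{Expected suprema of Gaussian chaoses\\ and a Khintchine inequality for tensors}
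\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the expected suprema in the classical formula for moments of Gaussian chaoses. For real chaoses of any order, the terms with three suprema are described, up to logarithmic factors, by deterministic tensor norms. The first new case is an analogue of the noncommutative Khintchine inequality for Gaussian tensors with three indices, and there the optimal factor is $\log n$ instead of $\sqrt{\log n}$. We give a similar description of the terms with one supremum for chaoses in Schatten classes and in $L_q$, $q\ge2$, and deduce concentration around the mean.
\end{abstract}

\section{Introduction}

Polynomials in Gaussian variables arise in stochastic integration, in limit theorems for $U$-statistics and in the study of structured random matrices (see \cite{dlPG,Jan,BLNH}). Decoupling reduces most questions about their size to chaoses of the form
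\[
S(A)=\sum_{\ii\in[n]^d}a_\ii\, g^1_{i_1}\cdots g^d_{i_d},
\]
where the $g^j_i$ are independent standard Gaussian variables and the coefficients $a_\ii$ lie in a Banach space $F$. By results of Borell \cite{Bo} and Arcones and Gin\'e \cite{AG}, for $p\ge1$ and up to constants depending on $d$,
\begin{equation}\label{eq:borell}
\|S(A)\|_p\sim^d\sum_{J\subset[d]}p^{|J|/2}W_J(A),\qquad
W_J(A)=\E\sup\Big\|\sum_\ii a_\ii\prod_{j\in J}x^j_{i_j}\prod_{j\notin J}g^j_{i_j}\Big\|,
\end{equation}
where the vectors $x^j$ run over the Euclidean unit ball.

The terms $W_J(A)$ are hard to evaluate, and much work has gone into avoiding them. Lata{\l}a \cite{La} found a deterministic formula for the moments of real chaoses. Adamczak, Lata{\l}a and Meller \cite{ALM} found one for $F=L_q$ and conjectured that in every Banach space the suprema can be moved outside the expectations. Proofs of their conjecture were recently given by Bednorz, Martynek and Meller \cite{BMM} for $d=2$ and by Zhao \cite{Zh} for all $d$. These results compare the whole sum in \eqref{eq:borell} with another sum, and they do not determine its terms. The terms are of independent interest: they are expected injective norms of Gaussian tensors, and they control the fluctuations of $\|S(A)\|$ around its mean.

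For real coefficients two levels are understood. If $|J|=1$, then $W_J(A)$ is comparable to the Hilbert--Schmidt norm of $A$. If $|J|=2$, then it is the expected operator norm of a random matrix, which the noncommutative Khintchine inequality \cite{LP} and its iterates \cite{HP,BLNH} determine up to logarithms. For $|J|=3$ the traces of powers used for matrices are no longer available. Sharp bounds are known for tensors with independent entries \cite{DW}. The bounds for general covariance, due to Lata{\l}a \cite{La}, Bandeira, Gopi, Jiang, Lucca and Rothvoss \cite{BGJLR} and Aden-Ali \cite{AA}, can be off by a power of $n$.

We determine the third level. In the simplest case, that of a symmetric real array with four indices, our result reads
\begin{equation}\label{eq:intro}
\frac{\sigma}{C}\le\E\sup_{x,y,z\in B_2^n}\sum_{i,j,k,l}a_{ijkl}\,g_ix_jy_kz_l\le C\sigma\log(en),
\qquad
\sigma^2=\sup_{y,z\in B_2^n}\sum_{i,j}\Big(\sum_{k,l}a_{ijkl}y_kz_l\Big)^2 .
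\end{equation}
The parameter $\sigma$ is the direct analogue of the variance parameter for matrices. The factor $\log(en)$ is optimal, so the factor $\sqrt{\log n}$ known from the matrix case is false for tensors. We prove a version of \eqref{eq:intro} for chaoses of every order, without symmetry, and a version for coefficients in Schatten classes and $L_q$ spaces. We do not settle the type 2 problem for tensors raised in \cite{BGJLR}; Remark \ref{rem:open} explains what is missing.

The proof chains along random approximations of the maximizing point. They are drawn from the square root of a Gaussian kernel matrix, and a telescoping sum of von Neumann entropies bounds their total information. Several ingredients come from elsewhere. The square root construction is the ``pretty good measurement'' of quantum information theory \cite{HW,BK}. The use of many copies of a vector goes back to Kerenidis and de Wolf \cite{KdW}, and similar telescoping appears in \cite{BH}. Chaining with mutual information was developed in \cite{AAV,Liu}. The closest earlier work is that of Kothari and Manohar \cite{KM1,KM2} on locally correctable codes with three queries. The spectral filter of Section \ref{sec:proofkey} was suggested by their long chain derivations, and our extremal example is a Reed--Muller code, as is theirs.

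The results are stated in Section \ref{sec:results}. All the upper bounds come from Theorem \ref{thm:key}, on bilinear families of matrices. Section \ref{sec:entropy} contains the entropy estimates needed for it and Section \ref{sec:proofkey} its proof. The other statements are derived in Section \ref{sec:proofs}. The Appendix lists the known results that we use.

\section{Notation and main results}\label{sec:results}

We put $[n]=\{1,\dots,n\}$. The letters $C,c$ denote positive universal constants and $C(d)$ a constant depending only on $d$; their values may change from line to line. The Euclidean norm is $|\cdot|$ and $B_2^n$ is its unit ball in $\R^n$. By $G$ we denote a standard real Gaussian vector. By $\gamma$ we denote a standard complex one, with independent coordinates distributed as $(g+ig')/\sqrt2$.

Let $A=(a_\ii)_{\ii\in[n]^d}$ be an array with values in a real Banach space $F$, and write $i_I=(i_j)_{j\in I}$. Let $\pp=\{I_1,\dots,I_k\}$ be a partition of a set $J\subset[d]$. For real arrays $x^r=(x^r_{i_{I_r}})$, $r\le k$, put
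\[
A[x]=\Big(\sum_{i_J}a_\ii\prod_{r=1}^kx^r_{i_{I_r}}\Big)_{i_{[d]\setminus J}},\qquad
\tn{A}_\pp=\sup_{|x^1|,\dots,|x^k|\le1}\E\|S(A[x])\| .
\]
These are the norms introduced in \cite{ALM}. If $J=[d]$, no randomness is left and we write $\|A\|_\pp$. We denote by $Z_J(A)$ the supremum in \eqref{eq:borell}, so that $W_J(A)=\E Z_J(A)$. The following lower bound holds in every Banach space.

\begin{lem}\label{lem:lower}
If $J$ consists of one element from each block of $\pp$, then $\tn{A}_\pp\le C(d)W_J(A)$.
\end{lem}

Our main result reverses it for three blocks.

\begin{thm}\label{thm:three}
Let $A$ be a real array of order $d\ge3$. Then
\[
\frac1{C(d)}\max_{|\pp|=3}\|A\|_\pp\le\max_{|J|=3}W_J(A)\le C(d)\log^{d-3}(en)\max_{|\pp|=3}\|A\|_\pp,
\]
where $\pp$ runs over the partitions of $[d]$ into three blocks.
\end{thm}

\begin{ex}\label{ex:tensor}
Let $d=4$, $T_i=(a_{ijkl})_{j,k,l}$ and $T=\sum_ig_iT_i$. After padding with zeros, every centered Gaussian tensor with three indices has this form. Its injective norm is $\|T\|_\inj=\sup_{x,y,z\in B_2^n}T(x,y,z)$. Put
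\begin{align*}
\sigma^2&=\sup_{x,y\in B_2^n}\max\big\{\E|T(\cdot,x,y)|^2,\ \E|T(x,\cdot,y)|^2,\ \E|T(x,y,\cdot)|^2\big\},\\
\sigma'&=\max\big\{\|A\|_{\{1\},\{2\},\{3,4\}},\ \|A\|_{\{1\},\{3\},\{2,4\}},\ \|A\|_{\{1\},\{4\},\{2,3\}}\big\}.
\end{align*}
Then Lemma \ref{lem:lower} and Theorem \ref{thm:three} give
\begin{equation}\label{eq:tensor}
\frac\sigma C\le\E\|T\|_\inj\le C\log(en)\max\{\sigma,\sigma'\}.
\end{equation}
If $A$ is symmetric, then $\sigma'=\sigma$ and we obtain \eqref{eq:intro}. By polarization, this says that for every quartic form $f$ on $\R^n$ the Gaussian width of $\nabla f(B_2^n)$ agrees with $\sup_{|x|\le1}\|\nabla^2f(x)\|_\HS$ up to a factor $C\log(en)$.
\end{ex}

\begin{prop}\label{prop:sharp}
For infinitely many $n$ there is a symmetric real array $A$ of order four with $\max_{|\pp|=3}\|A\|_\pp\le C$ and $W_{\{2,3,4\}}(A)\ge c\log n$.
\end{prop}

For the array in this proposition, \eqref{eq:intro} gives the exact order $\log n$. The bounds of \cite[Theorem 2]{La} and \cite{BGJLR} give $n^{1/3}$, and the matrix inequality applied to a flattening gives a bound of order at least $n^{1/2}$.

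The method also applies to any number of suprema. Let $\|A\|_{(I)}$ denote the norm $\|A\|_\pp$ for the partition of $[d]$ that consists of $I$ and singletons.

\begin{thm}\label{thm:half}
Let $A$ be a real array of order $d\ge3$. Then
\[
W_{\{2,\dots,d\}}(A)\le C\sqrt d\,\log(en)\max_{|I|=\lceil d/2\rceil}\|A\|_{(I)} .
\]
\end{thm}

\begin{rem}\label{rem:open}
We do not know whether $\sigma'$ can be removed from \eqref{eq:tensor} at the price of further logarithms. Since $\sigma^2\le\sum_i\|T_i\|_\inj^2$, this would show that the injective norm of tensors with three indices has a polylogarithmic type 2 constant; see \cite{BGJLR} and \cite[Conjecture 16]{RS}. We also do not know whether Theorem \ref{thm:three} holds with four suprema.
\end{rem}

\subsection{Schatten classes and $L_q$ spaces}
Let $S_q^N$ be the space of real $N\times N$ matrices with the Schatten norm $\|\cdot\|_{S_q}$; for $q=\infty$ this is the operator norm. Let $B=(b_{i_L})$ be an array of matrices and $R\subset L$. We write $B^R$ for the block matrix whose block in row $i_R$ and column $i_{L\setminus R}$ is $b_{i_L}$. For an $S_q^N$-valued array $A$ and a partition $\pp=\{I_1,\dots,I_k\}$ of $J\subset[d]$, define the deterministic norm
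\[
\fl{A}_\pp=\sup_{|x^1|,\dots,|x^k|\le1}\ \max_{R\subset[d]\setminus J}\big\|A[x]^R\big\|_{S_q}.
\]

\begin{thm}\label{thm:schatten}
Let $2\le q\le\infty$ and let $A$ take values in $S_q^N$. Then $\fl{A}_\pp\le C(d)\tn{A}_\pp$ for every $\pp$, and
\[
\frac1{C(d)}\max_{I\ne\emptyset}\fl{A}_{\{I\}}\le\max_{j\le d}W_{\{j\}}(A)\le C(d)\log^{d-1}(enN)\max_{I\ne\emptyset}\fl{A}_{\{I\}} .
\]
\end{thm}

For $L_q$ spaces the bound does not depend on the underlying measure space.

\begin{cor}\label{cor:Lq}
Let $2\le q<\infty$ and let $A$ take values in $L_q(\mu)$. Then
\[
\frac1{C(d)}\max_{I\ne\emptyset}\tn{A}_{\{I\}}\le\max_{j\le d}W_{\{j\}}(A)\le C(d,q)\log^{d-1}(en)\max_{I\ne\emptyset}\tn{A}_{\{I\}} .
\]
\end{cor}

In $L_q$ the norms $\tn{A}_\pp$ are comparable to explicit square functions \cite{ALM}, so this estimate is deterministic as well. In contrast with the moment estimates of \cite{BMM,Zh}, it does not extend to all Banach spaces.

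\begin{prop}\label{prop:general}
For all large $n$ there is a symmetric array $A$ of order two with values in $\ell_\infty^N$, $N=\lceil\exp(n^{1/3})\rceil$, such that $\max_{I\ne\emptyset}\tn{A}_{\{I\}}\le C$ and $W_{\{2\}}(A)\ge cn^{1/6}$.
\end{prop}

\subsection{Concentration around the mean}
The moment estimates of \cite{ALM,BMM,Zh} control the tail of $\|S(A)\|$ above a constant multiple of its mean. Theorem \ref{thm:schatten} gives a bound on deviations from the mean itself, in which the mean does not appear on the right.

\begin{thm}\label{thm:conc}
Let $2\le q\le\infty$ and let $A$ take values in $S_q^N$. Then for $p\ge1$,
\[
\Big\|\,\|S(A)\|-\E\|S(A)\|\,\Big\|_p\le C(d)\log^{d-1}(enN)\sum_{\pp}p^{|\pp|/2}\fl{A}_\pp,
\]
where $\pp$ runs over the partitions of nonempty subsets of $[d]$. For arrays with values in $L_q(\mu)$, $2\le q<\infty$, the same holds with the factor $C(d,q)\log^{d-1}(en)$ and with $\tn{A}_\pp$ in place of $\fl{A}_\pp$.
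\end{thm}

All the upper bounds above rest on the following statement.

\begin{thm}\label{thm:key}
Let $M\colon\R^K\times\R^K\to\R^{n\times n}$ be bilinear, $\emptyset\ne U\subset B_2^K\times B_2^K$ and $\sigma>0$. Assume that for every $(y,z)\in U$ we have $\|M(y,z)\|_\HS\le\sigma$, and that both sequences $M_k=M(e_k,z)$ and $M_k=M(y,e_k)$ satisfy
\begin{equation}\label{eq:rowcol}
\Big\|\sum_kM_k^TM_k\Big\|_\op\le\sigma^2,\qquad\Big\|\sum_kM_kM_k^T\Big\|_\op\le\sigma^2 .
\end{equation}
Then
\[
\E\sup_{(y,z)\in U}|M(y,z)^TG|\le C\sigma\sqrt{\log(en)\log(enK)} .
\]
\end{thm}

\section{Reformulation of Theorem \ref{thm:key} and entropy estimates}\label{sec:entropy}

Replace $M$ by the symmetric matrix $(\sqrt2\sigma)^{-1}\left(\begin{smallmatrix}0&M\\M^T&0\end{smallmatrix}\right)$ and approximate the supremum by maxima over finite sets. Theorem \ref{thm:key} then reduces to the following statement.

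\begin{thm}\label{thm:reform}
Let $H$ be a bilinear map from $\R^K\times\R^K$ to the real symmetric $n\times n$ matrices. Let $\Omega\subset B_2^n\times B_2^K\times B_2^K$ be finite and nonempty. Assume that for every $(x,y,z)\in\Omega$,
\begin{equation}\label{eq:assume}
\|H(y,z)\|_\HS\le1,\qquad\sum_kH(e_k,z)^2\preceq\mathrm{Id},\qquad\sum_kH(y,e_k)^2\preceq\mathrm{Id}.
\end{equation}
Then
\[
\E\max_{(x,y,z)\in\Omega}\langle G,H(y,z)x\rangle\le C\sqrt{\log(en)\log(enK)} .
\]
\end{thm}

In the rest of this section $\Omega$ is any finite subset of $\R^D$, and $\mu$ is a probability measure on $\Omega$ with positive weights $\mu_u$. We construct random approximations of a point with law $\mu$.

Let $\mathcal F$ be the Bargmann--Fock space of entire functions $f$ on $\C^D$ with $\|f\|^2=\E|f(\gamma)|^2<\infty$. The monomials $\xi^\alpha/\sqrt{\alpha!}$ form an orthonormal basis of $\mathcal F$. For $u\in\R^D$ put $\psi_u(\xi)=\exp(\sum_i\xi_iu_i-|u|^2/2)$. Expanding in monomials and completing the square, respectively, gives
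\begin{equation}\label{eq:fock}
\langle f,\psi_u\rangle=f(u)e^{-|u|^2/2}\quad(f\in\mathcal F),\qquad
\|f\psi_u\|^2=\E|f(u+\gamma)|^2\quad(f\text{ entire}).
\end{equation}
In particular $\langle\psi_u,\psi_v\rangle=e^{-|u-v|^2/2}$. For $\ell>0$ consider the matrix
\[
\Gamma_\ell=\big(\sqrt{\mu_u\mu_v}\,e^{-\ell|u-v|^2/2}\big)_{u,v\in\Omega}.
\]
It is the Gram matrix of the linearly independent vectors $\sqrt{\mu_u}\,\psi_{\sqrt\ell u}$, so it is positive definite, and its trace is one. Put
\[
\Theta_\ell=\Gamma_\ell^{1/2},\qquad\pi_\ell(u,v)=\Theta_\ell(u,v)^2 .
\]
Since $\sum_v\Theta_\ell(u,v)^2=\Gamma_\ell(u,u)=\mu_u$, the function $\pi_\ell$ is a symmetric probability distribution on $\Omega\times\Omega$ with marginals $\mu$. Let $P_\ell(u,v)=\pi_\ell(u,v)/\mu_u$ be the corresponding Markov kernel.

The first lemma bounds the information retained after two steps of $P_\ell$. We write $I(\cdot\,;\cdot)$ for mutual information and $\Ent(\rho)=-\tr\rho\log\rho$.

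\begin{lem}\label{lem:info}
Assume that $|u|^2\le3$ on $\Omega$. For $j\ge0$ let $(u_0,u_1,u_2)$ be a Markov chain with initial law $\mu$ and kernel $P_{2^j}$, and let $I_j=I(u_0;u_2)$. Then
\[
\sum_{j\ge0}2^{-j}I_j\le2+6\log(D+1).
\]
\end{lem}

\begin{proof}
Fix $\ell=2^j$ and put $\theta_u=\mu_u^{-1/2}\Theta_\ell e_u\in\R^\Omega$. Then $\langle\theta_u,\theta_v\rangle=e^{-\ell|u-v|^2/2}$. Consider the density matrix
\[
\rho=\sum_u\mu_u(\theta_u\otimes\theta_u)(\theta_u\otimes\theta_u)^T .
\]
Its nonzero eigenvalues are those of the Gram matrix of the vectors $\sqrt{\mu_u}\,\theta_u\otimes\theta_u$, which is $\Gamma_{2\ell}$. Both of its partial traces equal $\sum_u\mu_u\theta_u\theta_u^T=\Gamma_\ell$. Its diagonal entry at $(a,b)$ is $\sum_u\pi_\ell(a,u)\pi_\ell(u,b)/\mu_u$, so its diagonal is the law of $(u_0,u_2)$. By Theorem \ref{thm:lindblad},
\[
I_j\le2\Ent(\Gamma_{2^j})-\Ent(\Gamma_{2^{j+1}}).
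\]
After multiplication by $2^{-j}$ the right-hand sides telescope. As entropies are nonnegative, we get $\sum_j2^{-j}I_j\le2\Ent(\Gamma_1)$.

The operator $\sum_u\mu_u\langle\cdot,\psi_u\rangle\psi_u$ on $\mathcal F$ has the same nonzero eigenvalues as $\Gamma_1$. By concavity of $-t\log t$, its entropy is at most the Shannon entropy of its diagonal in the monomial basis. This diagonal is the law of a random multi-index $\alpha$ whose coordinates, given $u\sim\mu$, are independent Poisson variables with means $u_i^2$. Thus $\E\sum_i\alpha_i\le3$. Compare this law with the probability distribution $\nu(\alpha)=\prod_i(1-t)t^{\alpha_i}$, where $t=1/(D+1)$. Gibbs' inequality gives
\[
\Ent(\Gamma_1)\le-\E\log\nu(\alpha)\le D\log(1+1/D)+3\log(D+1)\le1+3\log(D+1).\qedhere
\]
\end{proof}

The second lemma identifies functions that change little in one step of $P_\ell$. It is essential that the two groups of variables are perturbed one at a time.

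\begin{lem}\label{lem:dist}
Split the coordinates into two groups, $u=(u^1,u^2)$, and let $\Phi\colon\C^D\to\C^n$ be entire. Assume that for all $u\in\Omega$,
\[
\E|\Phi(u^1+\ell^{-1/2}\gamma^1,u^2)-\Phi(u)|^2\le\varepsilon,\qquad
\E|\Phi(u^1,u^2+\ell^{-1/2}\gamma^2)-\Phi(u)|^2\le\varepsilon .
\]
Then $\sum_{u,v}\pi_\ell(u,v)|\Phi(u)-\Phi(v)|^2\le2\varepsilon$.
\end{lem}

\begin{proof}
By rescaling $\Omega$ and the argument of $\Phi$ we may assume that $\ell=1$. Write $\Gamma=\Gamma_1$ and $\Theta=\Theta_1$. Fix a coordinate $\phi$ of $\Phi$ and define
\begin{align*}
\alpha_u(\xi)&=\sqrt{\mu_u}\,\big(\phi(u^1,\xi^2)-\phi(u)\big)\psi_u(\xi),\\
\beta_u(\xi)&=\sqrt{\mu_u}\,\big(\phi(\xi^1,u^2)-\phi(u)\big)\psi_u(\xi).
\end{align*}
By \eqref{eq:fock} these functions belong to $\mathcal F$. Moreover, each of the sums $\sum_u\|\alpha_u\|^2$ and $\sum_u\|\beta_u\|^2$, added up over the coordinates of $\Phi$, is at most $\varepsilon$. Again by \eqref{eq:fock},
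\begin{align*}
\langle\alpha_u,\sqrt{\mu_v}\psi_v\rangle&=\Gamma(u,v)\big(\phi(u^1,v^2)-\phi(u)\big),\\
\langle\beta_v,\sqrt{\mu_u}\psi_u\rangle&=\Gamma(u,v)\big(\phi(u^1,v^2)-\phi(v)\big).
\end{align*}
The mixed value $\phi(u^1,v^2)$ cancels when we subtract these identities.

The vectors $\sqrt{\mu_v}\psi_v$ have Gram matrix $\Theta^2$. Hence there is an orthonormal system $(f_t)_{t\in\Omega}$ with $\sqrt{\mu_v}\psi_v=\sum_t\Theta(t,v)f_t$. Define matrices $Q(u,t)=\langle\alpha_u,f_t\rangle$ and $R(t,v)=\langle\beta_v,f_t\rangle$, and let $\Delta$ be the diagonal matrix with entries $\phi(u)$. The difference of the two identities reads
\[
\Gamma\Delta-\Delta\Gamma=Q\Theta-\Theta R .
\]
The left-hand side equals $\Theta X+X\Theta$, where $X=\Theta\Delta-\Delta\Theta$. In an orthonormal eigenbasis of $\Theta$, with eigenvalues $\lambda_a>0$, we therefore have
\[
X_{ab}=\frac{\lambda_bQ_{ab}-\lambda_aR_{ab}}{\lambda_a+\lambda_b},\qquad\text{so}\qquad|X_{ab}|^2\le|Q_{ab}|^2+|R_{ab}|^2 .
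\]
Together with Bessel's inequality this gives
\[
\sum_{u,v}\pi_1(u,v)|\phi(u)-\phi(v)|^2=\|X\|_\HS^2\le\sum_u\|\alpha_u\|^2+\sum_u\|\beta_u\|^2 .
\]
It remains to sum over the coordinates of $\Phi$.
\end{proof}

\section{Proof of Theorem \ref{thm:reform}}\label{sec:proofkey}

Lemma \ref{lem:dist} gives no useful bound for the map $(x,y,z)\mapsto H(y,z)x$ itself. Two of the three variables must be perturbed together, and the product of two perturbations is too large. We shall replace $H$ by a matrix function that removes its small eigenvalues. The perturbation of $H$ then has almost no effect on the perturbation of $x$.

In the next two lemmas $H_k$ are real symmetric $n\times n$ matrices and
\begin{equation}\label{eq:noise}
\Xi=\sum_k\gamma_kH_k,\qquad\sum_kH_k^2\preceq\beta^2\,\mathrm{Id}.
\end{equation}

\begin{lem}\label{lem:exp}
We have $\E\|\Xi^j\|_\HS^2\le n\,j!\,\beta^{2j}$ for $j\ge0$. Moreover, let $X_1,X_2$ be real symmetric matrices, $s_1,s_2\in\R$, let $V$ be any $n\times n$ matrix, and put $Y=e^{is_1(X_1+\Xi)}Ve^{is_2(X_2+\Xi)}$. Then $\E Y=e^{is_1X_1}Ve^{is_2X_2}$ and
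\[
\E\|Y-\E Y\|_\HS^2\le\big(e^{\beta^2(|s_1|+|s_2|)^2}-1\big)\|V\|_\HS^2 .
\]
\end{lem}

\begin{proof}
Let $V_0,\dots,V_j$ be deterministic matrices, all unitary except possibly $V_m$. We claim that
\begin{equation}\label{eq:word}
\E\|V_0\Xi V_1\cdots\Xi V_j\|_\HS^2\le j!\,\beta^{2j}\|V_m\|_\HS^2 .
\end{equation}
Put $c_{\mathbf k}=V_0H_{k_1}V_1\cdots H_{k_j}V_j$. By Wick's formula for complex Gaussian variables, the left-hand side equals $\sum_{\omega}\sum_{\mathbf k}\langle c_{\mathbf k},c_{\mathbf k\circ\omega}\rangle$, where $\omega$ runs over the permutations of $[j]$. This is at most $j!\sum_{\mathbf k}\|c_{\mathbf k}\|_\HS^2$. For every matrix $X$, both $\sum_k\|H_kX\|_\HS^2$ and $\sum_k\|XH_k\|_\HS^2$ are at most $\beta^2\|X\|_\HS^2$. Removing factors from both ends until only $V_m$ remains proves \eqref{eq:word}. The first assertion is the case in which all $V_i$ equal the identity.

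For the second one we use the Dyson series
\[
e^{is(X+\Xi)}=\sum_{j\ge0}(is)^j\int e^{ist_0X}\Xi e^{ist_1X}\cdots\Xi e^{ist_jX}\,dt,
\]
where the integral is over the simplex $t_i\ge0$, $\sum_it_i=1$, of measure $1/j!$. By \eqref{eq:word}, the part of $Y$ of degree $j$ in $\gamma$ has norm in $L_2(\HS)$ at most
\[
\sum_{j_1+j_2=j}\frac{|s_1|^{j_1}|s_2|^{j_2}}{j_1!\,j_2!}\sqrt{j!}\,\beta^j\|V\|_\HS=\frac{\beta^j(|s_1|+|s_2|)^j}{\sqrt{j!}}\|V\|_\HS .
\]
Homogeneous holomorphic polynomials of different degrees are orthogonal, so we may add the squares over $j\ge1$.
\end{proof}

Fix an odd function $b\in C^\infty(\R)$, supported in $[-2,2]$, with $b(t)=t$ on $[-1,1]$ and $|b(t)|\le|t|$ everywhere. Write $b(t)=\int\hat b(s)e^{ist}\,ds$, where $\hat b$ is a Schwartz function. Define
\[
\tau=\big(8\log(en)\big)^{-1/2},\qquad\chi(t)=\E\,b(t+\tau g),\qquad h(t)=t-\chi(t).
\]
The functions $\chi$ and $h$ extend to entire functions, and for every complex matrix $X$,
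\begin{equation}\label{eq:fourier}
\chi(X)=\int\hat b(s)e^{-\tau^2s^2/2}e^{isX}\,ds .
\end{equation}
On the real line $\chi$ is odd, $|\chi'|\le C$, and $|\chi(t)|\le2\Pro(|t+\tau g|\le2)$. Hence
\begin{equation}\label{eq:chi}
|\chi(t)|\le C\min\{|t|,1/|t|\},\qquad t\in\R\setminus\{0\}.
\end{equation}

\begin{lem}\label{lem:filter}
Assume \eqref{eq:noise} with $\beta=\tau/2$. Then for every real symmetric $X$ and every $x\in B_2^n$,
\[
\E|h(X+\Xi)x-h(X)x|^2\le C\beta^2,\qquad\E\|h(X+\Xi)\|_\HS^2\le C(\|X\|_\HS^2+1).
\]
\end{lem}

\begin{proof}
Lemma \ref{lem:exp} with $s_2=0$ and $V=xe_1^T$ gives
\[
\E|e^{is(X+\Xi)}x-e^{isX}x|^2\le e^{\beta^2s^2}-1\le\beta^2s^2e^{\beta^2s^2}.
\]
By \eqref{eq:fourier} and Minkowski's inequality, and since $\beta\le\tau$, the $L_2$ norm of $\chi(X+\Xi)x-\chi(X)x$ is at most $\beta\int|s\hat b(s)|\,ds$. Also $\E|\Xi x|^2\le\beta^2$. This proves the first bound.

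For the second bound we start from Duhamel's formula
\[
e^{is(X+\Xi)}-e^{is\Xi}=is\int_0^1e^{ist(X+\Xi)}Xe^{is(1-t)\Xi}\,dt .
\]
By Lemma \ref{lem:exp}, its right-hand side has norm in $L_2(\HS)$ at most $|s|e^{\beta^2s^2/2}\|X\|_\HS$. Using \eqref{eq:fourier} again we get
\[
\E\|h(X+\Xi)-h(\Xi)\|_\HS^2\le C\|X\|_\HS^2 .
\]
It remains to show that $\E\|h(\Xi)\|_\HS^2\le C$. Let $h(t)=\sum_jc_jt^j$. By orthogonality and Lemma \ref{lem:exp},
\[
\E\|h(\Xi)\|_\HS^2\le n\sum_j|c_j|^2j!\,\beta^{2j}=n\,\E|h(\beta\gamma_1)|^2 .
\]
The function $r(t)=t-b(t)$ vanishes on $[-1,1]$ and satisfies $|r(t)|\le2|t|$. For $\zeta\in\C$,
\[
|h(\zeta)|=\Big|\int r(t)\frac{e^{-(\zeta-t)^2/(2\tau^2)}}{\sqrt{2\pi}\,\tau}\,dt\Big|\le e^{(\operatorname{Im}\zeta)^2/(2\tau^2)}\,\E|r(\operatorname{Re}\zeta+\tau g)| .
\]
For $\zeta=\beta\gamma_1$ the real and imaginary parts are independent, and
\[
\E e^{(\operatorname{Im}\zeta)^2/\tau^2}=(1-\beta^2/\tau^2)^{-1/2}\le2 .
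\]
The variable $Z=\operatorname{Re}\zeta+\tau g$ is centered Gaussian with variance at most $2\tau^2$. Therefore
\[
\E|h(\beta\gamma_1)|^2\le8\,\E Z^2\mathbf 1_{\{|Z|>1\}}\le C\,\Pro(|Z|>1)^{1/2}\le Ce^{-1/(8\tau^2)}\le C/n.\qedhere
\]
\end{proof}

We return to the setting of Theorem \ref{thm:reform}. For $u=(x,y,z)$ write $w(u)=H(y,z)x$. Let $j_0$ be the least integer with $2^{j_0}\ge4\tau^{-2}$, and let $j_1=j_0+\lceil\log_2n\rceil$. Note that $2^{j_0}\le C\log(en)$.

\begin{lem}\label{lem:approx}
Assume \eqref{eq:assume} and let $\mu$ be a probability measure on $\Omega$ with positive weights. Then
\[
\sum_{j=j_0}^{j_1}2^j\sum_{u,v}\pi_{2^j}(u,v)|w(u)-w(v)|^2\le C\log(en).
\]
\end{lem}

\begin{proof}
Fix $j\ge j_0$ and put $\ell=2^j$ and $\eta_j=2/(\tau\sqrt\ell)\le1$. Consider the entire function
\[
\Phi_j(x,y,z)=\eta_j\,h\big(H(y,z)/\eta_j\big)x .
\]
We apply Lemma \ref{lem:dist} with $u^1=(x,y)$ and $u^2=z$. Fix $(x,y,z)\in\Omega$ and let $X=H(y,z)/\eta_j$. Adding $\ell^{-1/2}\gamma$ either to $y$ or to $z$ replaces $X$ by $X+\Xi$. By \eqref{eq:assume}, in both cases $\Xi$ satisfies \eqref{eq:noise} with $\beta=1/(\eta_j\sqrt\ell)=\tau/2$.

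By Lemma \ref{lem:filter}, perturbing $z$ changes $\Phi_j$ in mean square by at most $C\eta_j^2\beta^2=C/\ell$. The perturbations of $x$ and $y$ are independent, so perturbing both changes $\Phi_j$ in mean square by
\[
\eta_j^2\,\E|h(X+\Xi)x-h(X)x|^2+\frac{\eta_j^2}{\ell}\,\E\|h(X+\Xi)\|_\HS^2
\le\frac C\ell+\frac{C\eta_j^2(\eta_j^{-2}+1)}\ell\le\frac C\ell .
\]
Lemma \ref{lem:dist} now gives
\begin{equation}\label{eq:variance}
2^j\sum_{u,v}\pi_{2^j}(u,v)|\Phi_j(u)-\Phi_j(v)|^2\le C .
\end{equation}

Next, $w(u)-\Phi_j(u)=\eta_j\chi(H(y,z)/\eta_j)x$. The numbers $\eta_j$ form a geometric sequence with ratio $2^{-1/2}$, so \eqref{eq:chi} implies $\sum_j\chi(t/\eta_j)^2\le C$ for all real $t$. Diagonalizing $H(y,z)$ we obtain, for every $u\in\Omega$,
\begin{equation}\label{eq:bias}
\sum_{j\ge j_0}2^j|w(u)-\Phi_j(u)|^2=\frac4{\tau^2}\sum_{j\ge j_0}|\chi(H(y,z)/\eta_j)x|^2\le C\log(en).
\end{equation}
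The assertion follows from \eqref{eq:variance}, \eqref{eq:bias} and the triangle inequality, because $j_1-j_0+1\le C\log(en)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reform}]
Let $u=u(G)$ be a point of $\Omega$ at which $\langle G,w(u)\rangle$ is largest, with ties broken by a fixed order. Let $\mu$ be the law of $u$, and remove from $\Omega$ the points of measure zero. For $j_0\le j\le j_1$ let $v_j$ be obtained from $u$ by two steps of $P_{2^j}$. We choose the $v_j$ so that, given $u$, they are independent of each other and of $G$. Put
\[
I_j=I(u;v_j),\qquad r_j^2=\E|w(u)-w(v_j)|^2 .
\]
Lemma \ref{lem:info}, with $D=n+2K$, and Lemma \ref{lem:approx}, applied to each of the two steps, give
\begin{equation}\label{eq:twosums}
\sum_j2^{-j}I_j\le C\log(enK),\qquad\sum_j2^jr_j^2\le C\log(en).
\end{equation}
We decompose
\[
w(u)=w(v_{j_0})+\sum_{j=j_0}^{j_1-1}\big(w(v_{j+1})-w(v_j)\big)+\big(w(u)-w(v_{j_1})\big).
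\]
By data processing and conditional independence, $I(G;v_j)\le I_j$ and
\[
I(G;v_j,v_{j+1})\le I(u;v_j,v_{j+1})\le I_j+I_{j+1}.
\]
We apply Lemma \ref{lem:transport} to all terms of the decomposition but the last, for which we use the Cauchy--Schwarz inequality. Since $|w|\le1$ on $\Omega$, we get
\[
\E\langle G,w(u)\rangle\le\sqrt{2I_{j_0}}+\sum_{j=j_0}^{j_1-1}\sqrt{2(I_j+I_{j+1})}\,(r_j+r_{j+1})+\sqrt n\,r_{j_1}.
\]
By \eqref{eq:twosums}, $I_{j_0}\le C2^{j_0}\log(enK)\le C\log(en)\log(enK)$ and $nr_{j_1}^2\le C$. The middle sum is at most
\[
C\Big(\sum_j2^{-j}I_j\Big)^{1/2}\Big(\sum_j2^jr_j^2\Big)^{1/2}\le C\sqrt{\log(enK)\log(en)}.\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We pad arrays and matrices with zeros whenever their sizes have to match.

\subsection{Proofs of Lemma \ref{lem:lower} and Theorem \ref{thm:half}}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
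Let $\pp=\{I_1,\dots,I_k\}$ and $J\cap I_r=\{j_r\}$. Given $x^r$ with $|x^r|\le1$, define random vectors $\xi^r\in\R^n$ by
\[
\xi^r_{i_{j_r}}=\sum_{i_{I_r\setminus\{j_r\}}}x^r_{i_{I_r}}\prod_{j\in I_r\setminus\{j_r\}}g^j_{i_j}.
\]
They are independent and $\E|\xi^r|^2\le1$. The chaos $S(A[x])$ is the conditional expectation of
\[
\sum_\ii a_\ii\prod_{r=1}^k\xi^r_{i_{j_r}}\prod_{j\notin J}g^j_{i_j}
\]
given the vectors $g^j$ with $j\notin\bigcup\pp$. Hence
\[
\E\|S(A[x])\|\le\E\Big(Z_J(A)\prod_r|\xi^r|\Big)\le\|Z_J(A)\|_2 .
\]
The variable $Z_J(A)$ is the norm of a chaos with values in a space of multilinear maps, so Theorem \ref{thm:hyper} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
Split $\{3,\dots,d\}$ into sets $L$ and $L'$ with at most $\lceil d/2\rceil-1$ elements each. Put
\[
M(y,z)_{i_1i_2}=\sum_{i_3,\dots,i_d}a_\ii\,y_{i_L}z_{i_{L'}} .
\]
Let $U$ consist of the pairs $y=\bigotimes_{j\in L}x^j$, $z=\bigotimes_{j\in L'}x^j$ with $x^j\in B_2^n$, where an empty product is $1$. Then $W_{\{2,\dots,d\}}(A)=\E\sup_U|M(y,z)^TG|$. On $U$ we have $\|M(y,z)\|_\HS\le\|A\|_{(\{1,2\})}$. The four norms in \eqref{eq:rowcol} are bounded by $\|A\|_{(I)}^2$ with $I=\{1\}\cup L$, $\{2\}\cup L$, $\{1\}\cup L'$ and $\{2\}\cup L'$. Since $\|A\|_{(I)}$ increases with $I$, Theorem \ref{thm:key} with $K=n^d$ gives the result.
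\end{proof}

\subsection{Proofs of Theorems \ref{thm:schatten} and \ref{thm:three} and of Corollary \ref{cor:Lq}}
For an $S_q^N$-valued array write $m(A)=\max_{I\ne\emptyset}\fl{A}_{\{I\}}$. We begin with order two.

\begin{prop}\label{prop:two}
If $A=(a_{ij})_{i,j\le n}$ takes values in $S_q^N$ and $2\le q\le\infty$, then
\[
\E\sup_{x\in B_2^n}\Big\|\sum_{i,j}a_{ij}g_ix_j\Big\|_{S_q}\le C\sqrt{\log(en)\log(enN)}\;m(A).
\]
\end{prop}

\begin{proof}
Let $r\in[1,2]$ be the exponent conjugate to $q$, and let $\langle\varphi,a\rangle=\tr\varphi^Ta$. Put $M_\varphi=(\langle\varphi,a_{ij}\rangle)_{i,j}$. The left-hand side equals $\E\sup|M_\varphi^TG|$, with the supremum over $\|\varphi\|_{S_r}\le1$. For such $\varphi$ we have $\|M_\varphi\|_\HS\le m(A)$.

For sequences $y=(y_\kappa)_{\kappa\le N}$ and $z=(z_\kappa)_{\kappa\le N}$ of $N\times N$ matrices, viewed as vectors in $\R^{N^3}$, define
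\[
M(y,z)=M_{\varphi(y,z)},\qquad\varphi(y,z)=\sum_{\kappa=1}^N\kappa\,y_\kappa z_\kappa^T .
\]
Let $\varphi=\sum_ls_lu_lv_l^T$ be a singular value decomposition, with $s_l>0$ and $\sum_ls_l^r\le1$. Put $\kappa_l=\min\{\lceil s_l^{1-r}\rceil,N\}$ and
\[
y_\kappa=\sum_{l:\,\kappa_l=\kappa}\sqrt{s_l/\kappa}\;u_le_l^T,\qquad
z_\kappa=\sum_{l:\,\kappa_l=\kappa}\sqrt{s_l/\kappa}\;v_le_l^T .
\]
Then $\varphi(y,z)=\varphi$ and
\[
|y|^2=|z|^2=\sum_l\frac{s_l}{\kappa_l}\le\sum_l\Big(s_l^r+\frac1N\Big)\le2 .
\]

We now check \eqref{eq:rowcol}. Let $x\in B_2^n$ and $b_i=\sum_ja_{ij}x_j$. The $i$-th coordinate of $M(y',z)x$ is $\sum_\kappa\kappa\langle y'_\kappa,b_iz_\kappa\rangle$. Therefore
\[
\sum_k|M(e_k,z)x|^2=\sum_{i,\kappa}\kappa^2\|b_iz_\kappa\|_\HS^2=\tr\Big(\sum_ib_i^Tb_i\cdot\sum_l\kappa_ls_lv_lv_l^T\Big).
\]
Here $\|\sum_ib_i^Tb_i\|_{S_{q/2}}\le m(A)^2$ and $\kappa_ls_l\le2s_l^{2-r}$. The exponent conjugate to $q/2$ is $r/(2-r)$, and the sequence $(s_l^{2-r})$ has norm at most one for this exponent. By H\"older's inequality for Schatten norms, the trace is at most $2m(A)^2$. The other three bounds in \eqref{eq:rowcol} follow in the same way, after transposing the matrices $a_{ij}$, exchanging $i$ and $j$, or both. It remains to apply Theorem \ref{thm:key} to the map $2M$ and the pairs $(y,z)/\sqrt2$, with $K=N^3$ and $\sigma=2m(A)$.
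\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schatten}]
Let $b_i$ be matrices and $Y=\sum_ig_ib_i$. Since $q\ge2$,
\[
\Big\|\sum_ib_i^Tb_i\Big\|_{S_{q/2}}=\|\E Y^TY\|_{S_{q/2}}\le\E\|Y\|_{S_q}^2 .
\]
The left-hand side is the squared $S_q$ norm of the block column formed by the $b_i$. The same bound holds for the block row. Applying this to one index at a time gives $\|B^R\|_{S_q}^2\le\E\|S(B)\|_{S_q}^2$ for every array $B$ and every $R$. By Theorem \ref{thm:hyper}, $\fl{A}_\pp\le C(d)\tn{A}_\pp$. The lower bound now follows from Lemma \ref{lem:lower}.

We prove the upper bound by induction on $d$, simultaneously for all $n$ and $N$. For $d=1$ we have $W_{\{1\}}(A)=m(A)$. Let $d\ge2$; by symmetry it is enough to estimate $W_{\{1\}}(A)$. Proposition \ref{prop:two}, applied to the first two indices conditionally on $g^3,\dots,g^d$, gives
\[
W_{\{1\}}(A)\le C\log(enN)\sum_{k=1}^5W_{\{1\}}(A_k)
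\]
for the following arrays of order $d-1$. In $A_1$ the indices $i_1,i_2$ are merged into a single first index. In $A_2,\dots,A_5$ one of $i_1,i_2$ is attached to the row index or to the column index of the matrices, and the other becomes the first index.

Every block matrix in the definition of $m(A_k)$ also occurs in the definition of $m(A)$, up to the order of rows and columns and added zeros. Hence $m(A_k)\le m(A)$. The indices of $A_k$ range over at most $n^2$ values, and its entries are matrices of size at most $nN$. The induction hypothesis completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
The lower bound follows from Lemma \ref{lem:lower}. Let $J=\{j,k,l\}$. Treating $i_k$ and $i_l$ as the row and column index of a matrix turns $A$ into an array $A'$ of order $d-2$ with values in $S_\infty^n$, and $W_J(A)=W_{\{j\}}(A')$. Each $\fl{A'}_{\{I\}}$ is a maximum of norms $\|A\|_\pp$ over partitions with three blocks, namely $I$, a block containing $k$ and a block containing $l$. Now apply Theorem \ref{thm:schatten} to $A'$.
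\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lq}]
The entries of $A$ span a space of dimension at most $n^d$. By Theorem \ref{thm:BLM} it is $2$-isomorphic to a subspace of $\ell_q^N$ with $\log(enN)\le C(d,q)\log(en)$. The space $\ell_q^N$ is the diagonal of $S_q^N$. The quantities $W_J(A)$ and $\tn{A}_\pp$ change by at most a factor $2$ under the isomorphism, so Theorem \ref{thm:schatten} and Lemma \ref{lem:lower} apply.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conc}}
The gradient of $\|S(A)\|$ in the variable $g^j$ has length at most $Z_{\{j\}}(A)$ almost everywhere. By Theorem \ref{thm:pisier},
\begin{equation}\label{eq:grad}
\Big\|\,\|S(A)\|-\E\|S(A)\|\,\Big\|_p\le C\sqrt p\sum_{j=1}^d\|Z_{\{j\}}(A)\|_p .
\end{equation}
The variable $Z_{\{j\}}(A)$ is the norm of a chaos of order $d-1$ with values in the space of operators from $\ell_2^n$ to $S_q^N$. Theorem \ref{thm:ALM}, applied in that space, gives
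\[
\|Z_{\{j\}}(A)\|_p\le C(d)\sum_{\pp,\pp'}p^{|\pp|/2}\sup_xW_{\{j\}}(A_{x,\pp'}).
\]
Here $\pp$ and $\pp'$ are disjoint families whose union is a partition of $[d]\setminus\{j\}$, and $x$ ranges over the arrays of norm at most one associated with $\pp$. The array $A_{x,\pp'}$ is obtained from $A[x]$ by merging each block of $\pp'$ into a single index.

We have $m(A_{x,\pp'})\le\max_I\fl{A}_{\pp\cup\{I\}}$, where $I$ runs over the nonempty sets disjoint from $\bigcup\pp$. By Theorem \ref{thm:schatten},
\begin{equation}\label{eq:Zj}
\sqrt p\,\|Z_{\{j\}}(A)\|_p\le C(d)\log^{d-1}(enN)\sum_{\pp\ne\emptyset}p^{|\pp|/2}\fl{A}_\pp .
\end{equation}
Together with \eqref{eq:grad} this proves the first assertion.

In \eqref{eq:Zj} we may replace $\fl{A}_\pp$ by $\tn{A}_\pp$. The resulting inequality transfers to $L_q(\mu)$ exactly as in the proof of Corollary \ref{cor:Lq}. Since \eqref{eq:grad} holds in every Banach space, the second assertion follows.\qed

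\subsection{Proofs of Propositions \ref{prop:sharp} and \ref{prop:general}}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $n=5^m$ and identify $[n]$ with $\mathbb F_5^m$. Put $a_\ii=1$ if $\ii$ has the form $(u,u+v,u+2v,u+3v)$, and $a_\ii=0$ otherwise. Any two terms of such a progression determine $u$ and $v$. Thus grouping the four indices into two pairs always gives a permutation matrix, and $\|A\|_\pp\le1$ whenever $|\pp|=3$.

For a quadratic form $f$ on $\mathbb F_5^m$ let $\phi_f(u)=n^{-1/2}e^{2\pi if(u)/5}$, a unit vector in $\C^n$. Third differences of $f$ vanish, that is,
\[
f(u)-3f(u+v)+3f(u+2v)-f(u+3v)=0 .
\]
It follows that
\[
\sum_{j,k,l}a_{ujkl}\,\phi_{3f}(j)\phi_{-3f}(k)\phi_f(l)=\phi_f(u).
\]
Splitting the three vectors into real and imaginary parts gives
\[
\E\max_f\Big|\sum_ug_u\phi_f(u)\Big|\le8W_{\{2,3,4\}}(A).
\]
By the standard evaluation of quadratic Gauss sums, $|\langle\phi_f,\phi_{f'}\rangle|\le5^{-1/2}$ for $f\ne f'$. Hence the $5^{m(m+1)/2}$ points $(\operatorname{Re}\phi_f,\operatorname{Im}\phi_f)\in\R^{2n}$ are at mutual distance at least one. Their Gaussian width is at most $16W_{\{2,3,4\}}(A)$, so Theorem \ref{thm:sud} gives $W_{\{2,3,4\}}(A)\ge cm\ge c\log n$.

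To obtain a symmetric array, use the index set $[4]\times[n]$. Place $a_\ii$ at $((1,i_1),\dots,(4,i_4))$ and at all permutations of this quadruple, and put zeros elsewhere. The partition norms with three blocks are then at most $24$. Restricting the three deterministic vectors to the second, third and fourth copy of $[n]$ shows that $W_{\{2,3,4\}}$ does not decrease.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:general}]
Let $\delta=3n^{-1/3}$. Hoeffding's inequality and a union bound, applied to random sign vectors, give unit vectors $t_1,\dots,t_N\in\R^n$ with $|\langle t_k,t_l\rangle|\le\delta$ for $k\ne l$. Put $a_{ij}=(t_k(i)t_k(j))_{k\le N}$. By Theorem \ref{thm:sud},
\[
W_{\{2\}}(A)=\E\max_k|\langle t_k,G\rangle|\ge cn^{1/6}.
\]
Clearly $\tn{A}_{\{\{1,2\}\}}=1$. Fix $x\in B_2^n$ and order the vectors so that $|\langle t_k,x\rangle|$ is nonincreasing. The Gram matrix of $t_1,\dots,t_k$ has norm at most $1+k\delta$, so $\langle t_k,x\rangle^2\le1/k+\delta$. Consequently
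\[
\E\max_k|\langle t_k,x\rangle\langle t_k,G\rangle|\le\E\max_k\frac{|\langle t_k,G\rangle|}{\sqrt k}+C\sqrt{\delta\log N}\le C .
\]
This bounds $\tn{A}_{\{\{2\}\}}$, which equals $\tn{A}_{\{\{1\}\}}$ by symmetry.
\end{proof}

\appendix
\section{}

For reference we state the standard results used above.

\begin{thm}[{\cite[Section 3.2]{dlPG}}]\label{thm:hyper}
For an array $A$ of order $d$ with values in a Banach space, $(\E\|S(A)\|^2)^{1/2}\le C(d)\E\|S(A)\|$.
\end{thm}

\begin{thm}[Sudakov minoration, {\cite[Section 3.3]{LT}}]\label{thm:sud}
If $t_1,\dots,t_N\in\R^n$ are at mutual distance at least $\varepsilon$, then $\E\max_k\langle t_k,G\rangle\ge c\varepsilon\sqrt{\log N}$.
\end{thm}

\begin{thm}[Maurey and Pisier, \cite{Pi}]\label{thm:pisier}
If $f$ is locally Lipschitz and $f(G)$ is integrable, then for $p\ge1$ we have $\|f(G)-\E f(G)\|_p\le C\sqrt p\,\|\,|\nabla f(G)|\,\|_p$.
\end{thm}

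\begin{thm}[{\cite[Theorem 2.1]{ALM}}]\label{thm:ALM}
For an array $A$ of order $d$ with values in a normed space and $p\ge1$,
\[
\|S(A)\|_p\le C(d)\sum_{\pp,\pp'}p^{|\pp|/2}\sup_x\E\Big\|\sum_{i_{\bigcup\pp'}}A[x]_{i_{\bigcup\pp'}}\prod_{I\in\pp'}g^I_{i_I}\Big\| .
\]
The sum is over disjoint families $\pp,\pp'$ whose union is a partition of $[d]$. The supremum is over the arrays of norm at most one associated with $\pp$, and the $g^I_{i_I}$ are independent standard Gaussian variables.
\end{thm}

\begin{thm}[\cite{BLM}]\label{thm:BLM}
Let $2\le q<\infty$. Every $k$-dimensional subspace of $L_q(\mu)$ is $2$-isomorphic to a subspace of $\ell_q^N$ with $N\le C(q)k^q$.
\end{thm}

The next statement is the monotonicity of relative entropy, applied to the map that keeps only the diagonal of a matrix.

\begin{thm}[\cite{Li}]\label{thm:lindblad}
Let $\rho$ be a positive semidefinite matrix of trace one on $\C^\Omega\otimes\C^\Omega$, with partial traces $\rho_1,\rho_2$. If the law of $(X,Y)$ is the diagonal of $\rho$, then $I(X;Y)\le\Ent(\rho_1)+\Ent(\rho_2)-\Ent(\rho)$.
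\end{thm}

\begin{lem}\label{lem:transport}
If $Y$ is a random vector in $\R^n$ with finitely many values, then
\[
\E\langle G,Y\rangle\le\sqrt{2I(G;Y)\,\E|Y|^2}.
\]
\end{lem}

\begin{proof}
By the variational formula for relative entropy, a law with mean $a$ has relative entropy at least $|a|^2-\log\E e^{\langle a,G\rangle}=|a|^2/2$ with respect to the law of $G$. Applying this to the conditional laws of $G$ given $Y$ yields $\E|\E(G\mid Y)|^2\le2I(G;Y)$. Now use the Cauchy--Schwarz inequality.
\end{proof}

\end{document}
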